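\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}

\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bL}{\mathbf L}
\newcommand{\bM}{\mathbf M}
\newcommand{\bT}{\mathbf T}
\newcommand{\bU}{\mathbf U}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Torus actions in positive characteristic]{Torus actions on quotients of split semisimple groups in positive characteristic}
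\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, up to zero entropy and rank one factors, the ergodic measures for a maximal split torus acting on an $S$-arithmetic quotient of a semisimple group over a global function field. The group is assumed to split at the places in $S$. Its type, its form over the global field, and the characteristic are arbitrary. This extends the theorem of Einsiedler, Lindenstrauss and Mohammadi on inner type lattices in $\SL_d$.
\end{abstract}

\maketitle

\section{Introduction}

Consider a quotient $X=G/\Gamma$ of a locally compact second countable group by a discrete subgroup. A probability measure $\nu$ on $X$ is \emph{homogeneous} if it is invariant under a closed subgroup $\Sigma$ and concentrated on one closed $\Sigma$-orbit. Given a closed abelian subgroup $A<G$, we follow \cite{ELM} and call $\mu$ \emph{almost homogeneous} if
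\begin{equation}\label{eq:ah}
\mu=\int_{A/A\cap\Sigma}a_*\nu\,da
\end{equation}
for such a pair $(\nu,\Sigma)$ with $A/A\cap\Sigma$ compact. Compact groups always carry their Haar probability measure.

Fix a global function field $K$ of characteristic $p$ and a finite nonempty set $S$ of places. Write $K_S=\prod_{v\in S}K_v$, and let $\mathcal O_S$ be the ring of $S$-integers. Let $\bG$ be a connected semisimple $K$-group which \emph{splits over $K_v$ for each $v\in S$}, and choose a $K_v$-split maximal torus $\mathbf A_v$ at each of these places. We put
\[
G=\bG(K_S),\qquad A=\prod_{v\in S}\mathbf A_v(K_v),\qquad X=G/\Gamma,
\]
where $\Gamma<G$ is commensurable with $\bG(\mathcal O_S)$. An $A$-invariant measure $\mu$ has \emph{positive entropy} if $h_\mu(a)>0$ for some $a\in A$.

Einsiedler, Lindenstrauss and Mohammadi \cite[Thm.~1.1]{ELM} proved that ergodic measures of positive entropy are almost homogeneous when $S=\{v\}$, $G=\SL_d(K_v)$ with $d\ge3$, and $\Gamma$ is of inner type. They raised the problem of finding a counterpart of the general classification \cite{EL-tori} known in characteristic zero. We solve this problem for all the spaces $X$ above.

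\subsection{Measure classification for split groups}

We first describe the groups that appear as stabilizers. Let $\bH$ be a split, simply connected, absolutely almost simple group over a local field $k$ of characteristic $p$, with a fixed split maximal torus. A \emph{subfield subgroup} of $\bH(k)$ is the closed subgroup generated by the groups $u_\alpha(l_\alpha)$, where $\alpha$ runs over all roots, $(u_\alpha)$ is a Chevalley system for the torus, and for some infinite closed subfield $l\subset k$ either
\begin{itemize}
\item $l_\alpha=l$ for every $\alpha$, or
\item there are two root lengths, the ratio of their squares is $p$, and $l_\alpha=l$ for short roots while $l_\alpha=l^p$ for long roots.
\end{itemize}
The first kind is the Chevalley group over $l$. The second comes from the special isogenies in characteristics $2$ and $3$.

We say that a connected $K$-subgroup $\bL\subset\bG$ \emph{carries} $\mu$ if, with $L=\bL(K_S)$, there is $g\in G$ such that
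\begin{equation}\label{eq:carry}
g^{-1}Ag\subset L\qquad\text{and}\qquad\mu(gL\Gamma/\Gamma)=1 .
\end{equation}
Such a group is reductive and its central torus $\bT$ is $K$-anisotropic (Lemma~\ref{lem:carrier}). There is therefore a central $K$-isogeny
\[
\pi:\bT\times\prod_{j=1}^r\cR_{K_j/K}(\bH_j)\to\bL ,
\]
where $K_j/K$ is finite and separable, $\bH_j$ is a simply connected absolutely almost simple $K_j$-group, and $\cR$ is restriction of scalars. Let $S_j$ be the set of places of $K_j$ above $S$. Put $T=\bT(K_S)$ and $H_j=\prod_{w\in S_j}\bH_j(K_{j,w})$. Then $\pi^{-1}(g^{-1}Ag)=T\times\prod_jA_j$ with $A_j$ a split maximal torus of $H_j$, and $A'=g\pi(T\times\prod_j A_j)g^{-1}$ is closed and cocompact in $A$. Choose an $S$-arithmetic group $\Gamma_0<\bT(K)$ and $S_j$-arithmetic groups $\Gamma_j<\bH_j(K_j)$ which $\pi$ maps into $\Gamma$. Then $h\mapsto g\pi(h)\Gamma$ induces a map
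\[
\bar\pi:T/\Gamma_0\times\prod_{j=1}^rH_j/\Gamma_j\to X .
\]
Let $m_T$ be the Haar measure of the compact group $T/\Gamma_0$.

\begin{thm}\label{thm:main}
Every $A$-invariant ergodic probability measure $\mu$ on $X$ is carried by a group $\bL$ for which
\begin{equation}\label{eq:main}
\mu=\int_{A/A'}a_*\bar\pi_*(m_T\times\mu_1\times\dots\times\mu_r)\,da .
\end{equation}
Here $\mu_j$ is an $A_j$-invariant ergodic probability measure on $H_j/\Gamma_j$, and for each $j$ one of the following holds.
\begin{enumerate}
\item[(I)] The measure $\mu_j$ is almost homogeneous with $\Sigma=EC$, where $E=\prod_{w\in S_j}E_w$ is a product of subfield subgroups and $C<A_j$ normalizes $E$.
\item[(R)] We have $S=\{v\}$, $K_j=K$ and $H_j\cong\SL_2(K_v)$.
\item[(Z)] We have $h_{\mu_j}(a)=0$ for all $a\in A_j$.
\end{enumerate}
Conversely, let $\bL$ be a connected reductive $K$-subgroup with anisotropic central torus, and suppose $g^{-1}Ag\subset L$. Then \eqref{eq:main} is $A$-invariant and ergodic for every choice of invariant ergodic measures $\mu_j$.
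\end{thm}

Most of the work goes into the following case.

\begin{thm}\label{thm:simple}
Assume that $\bG$ is simply connected and absolutely almost simple, that $\Gamma\subset\bG(K)$, and that $|S|\rank\bG\ge2$. Let $\mu$ be an $A$-invariant ergodic probability measure of positive entropy which is not carried by a proper subgroup of $\bG$. Then $\mu$ is almost homogeneous with $\Sigma=EC$, where $E=\prod_{v\in S}E_v$ is a product of subfield subgroups and $C<A$ normalizes $E$.
\end{thm}

\subsection{Forms of $\SL_d$}

By the arithmeticity theorem \cite{Ma,Ve}, Theorem~\ref{thm:main} applies to \emph{every} lattice in $\SL_d(k)$, for $d\ge3$ and $k$ a local field of positive characteristic. Alternative (R) is needed already here. For instance, the special unitary group of a diagonal hermitian form contains $\bL=\mathrm S(\mathrm U_2\times\mathrm U_1^{d-2})$, and any ergodic measure of the corresponding rank one action may be inserted in \eqref{eq:main}. This is the mechanism of the examples of Rees, see \cite{EK1}. For the following groups, (R) and (Z) disappear under positive entropy.

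\begin{cor}\label{cor:SL}
Let $\bG$ be either
\begin{enumerate}
\item $\SL_1(B)$, with $B$ a central simple $K$-algebra of degree $d$, or
\item $\SU(D,\tau)$, with $D$ a central division algebra of degree $d$ over a separable quadratic extension $K'/K$ and $\tau$ a $K'/K$-involution.
\end{enumerate}
Suppose that $\bG$ splits at the places in $S$ and that $(d-1)|S|\ge2$. Then every $A$-invariant ergodic probability measure of positive entropy on $X$ is almost homogeneous.
\end{cor}

Case (1) with $|S|=1$ is \cite[Thm.~1.1]{ELM}. Case (2) gives the same conclusion for a class of outer lattices. Case (1) with $d=2$ includes the lattice $\SL_2(\mathbb F_q[t,t^{-1}])$ in $\SL_2(\mathbb F_q((t)))\times\SL_2(\mathbb F_q((t^{-1})))$, and is a function field analogue of the classification for products of $\SL_2$ in \cite{Li}.

\subsection{Earlier work and the main differences}

The form of Theorem~\ref{thm:main} is modelled on the theorem of Einsiedler and Lindenstrauss \cite{EL-tori}, where the division into toral, invariant, rank one and zero entropy factors appears. Their theorem also allows groups that are not split at $S$, and tori in only some of the local factors. We do not treat these cases, and we say nothing new about zero entropy measures or about the joinings studied in \cite[Thm.~1.2]{ELM}. In positive characteristic we know of no classification for maximal tori beyond \cite{ELM}. The later paper \cite{EL-sym} proves, in any characteristic, an inequality between the entropy contributions of opposite roots.

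Our overall strategy is that of \cite{ELM}. The high entropy method \cite{EK1,EK2} and the low entropy method \cite{Li,EKL,EL-low} give some invariance of the leafwise measures. Conditioning on the Pinsker $\sigma$-algebra turns this into invariance under a copy of $\SL_2$ over a subfield. Then the theorem of Mohammadi and Salehi Golsefidy \cite{MS} applies. Three steps need different arguments in our setting.

First, commutator relations degenerate in characteristics $2$ and $3$, so the roots with positive entropy contribution need not form a closed subsystem. In \S\ref{sec:high} we show that they are still stable under their own reflections, which suffices.

Second, \cite{ELM} identifies the stabilizers by means of Pink's theorem \cite{Pi} and the arithmetic results of \cite[\S7]{MS}. The latter rest on the structure theory of pseudo-reductive groups, which is used there for $p>3$ or for type $A$. We take from \cite{MS} only the homogeneity statement, valid in all characteristics, and read off the stabilizer from the leafwise measures.

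Third, invariance obtained at one place has to be propagated to the others. We do this in \S\ref{sec:places} by estimating the size of a compact subgroup of the stabilizer in two ways.

\section{Notation}

\subsection{}
Algebraic groups are affine and smooth. A \emph{subfield} $l$ of a local field $k$ is always closed and infinite, so that $[k:l]<\infty$ and $[l:l^p]=p$. The Zariski closure of a subgroup of $\bG(K)$ is defined over $K$, and its formation commutes with field extensions. We often use Poincar\'e recurrence in the following form.
\begin{enumerate}
\item[(PR)] If $a$ preserves a finite measure and a measurable function $f$ with values in $[0,\infty]$ satisfies $f(ax)=\kappa f(x)$ for a positive constant $\kappa\ne1$, then $f\in\{0,\infty\}$ almost everywhere.
\end{enumerate}

\subsection{}\label{sec:roots}
From here to the end of \S\ref{sec:simple}, except in Lemma~\ref{lem:carrier}, the data $\bG$, $\Gamma$, $\mu$ are as in Theorem~\ref{thm:simple}. Put $G_v=\bG(K_v)$ and let $\Phi_v$ be the root system of $\mathbf A_v$. Let $\Phi$ be the orthogonal disjoint union of the $\Phi_v$, with inner product $(\cdot,\cdot)$ and reflections $\sigma_\alpha$. For $\alpha\in\Phi_v$ put $k_\alpha=K_v$.

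Fix Chevalley systems $u_\alpha:k_\alpha\to U_\alpha$. Let $\bU_\alpha$ be the algebraic root group, $\check\alpha$ the coroot, and $\varphi_\alpha:\SL_2(k_\alpha)\to G$ the embedding that sends the upper and lower unipotent matrices $u^\pm(r)$ to $u_{\pm\alpha}(r)$. For $\alpha\ne\pm\beta$ we have \cite[\S5.2]{Ca}
\begin{equation}\label{eq:comm}
[u_\alpha(r),u_\beta(s)]=\prod_{i,j\ge1}u_{i\alpha+j\beta}(C_{ij}r^is^j),\qquad C_{1j}=\pm\binom{n+j}{j},
\end{equation}
where the product is over the roots $i\alpha+j\beta$ and $n$ is the largest integer with $\alpha-n\beta\in\Phi$.

We write $G[n]$ for the product over $v\in S$ of the principal congruence subgroups of level $n$ of the Chevalley models. Call $b\in A$ \emph{admissible} if $|\beta(b)|=1$ implies $\beta(b)=1$, and \emph{regular} if $|\beta(b)|\ne1$ for all $\beta\in\Phi$. For admissible $b$, let $W^\pm(b)$ be the product of the $U_\beta$ with $|\beta(b)|^{\pm1}>1$, and let $Z(b)$ be the centralizer of $b$. The product map $W^-(b)\times Z(b)\times W^+(b)\to G$ is a homeomorphism onto an open set, and $G[1]$ is the product of its intersections with the three factors.

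\section{Preliminary results}

\subsection{Closed subgroups normalized by a diagonal element}

The first lemma is a known consequence of the tidying procedure of Willis \cite{Wi,BW}; we include the short argument. It does not involve $\Gamma$, and applies also to $G=\SL_2(k)$.

\begin{lem}\label{lem:tidy}
If a closed subgroup $H<G$ is normalized by an admissible element $b$, then $(H\cap W^-(b))(H\cap Z(b))(H\cap W^+(b))$ is a neighborhood of $1$ in $H$.
\end{lem}

\begin{proof}
Put $O=H\cap G[1]$, $O_n=\bigcap_{i=0}^nb^iOb^{-i}$ and $O_\pm=\bigcap_{i\ge0}b^{\pm i}Ob^{\mp i}$. The compact groups $O_n$ decrease to $O_+$, so $O_n\subset O_+\cdot b^{-1}Ob$ for some $n$. For $m\ge n$ it follows that
\[
O_m\subset O_+(O_m\cap b^{-1}Ob)=O_+\cdot b^{-1}O_{m+1}b .
\]
Since $b^{-1}O_+b\subset O_+$, iteration gives $O_n\subset O_+\cdot\bigcap_{i=-j}^nb^iOb^{-i}$ for all $j\geq0$. By compactness $O_n\subset O_+O_-$, and taking inverses gives $O_n\subset O_-O_+$. An element $h\in O_\pm$ has the form $zw$ with $z\in Z(b)$ and $w\in W^\pm(b)$. Then $z=\lim_{i\to\infty} b^{\mp i}hb^{\pm i}$ lies in $H$, and hence so does $w$.
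\end{proof}

The next lemma takes the place of the appeal to \cite{Pi} in \cite{ELM}. Put $U^\pm=u^\pm(k)$.

\begin{lem}\label{lem:sl2}
Let $k$ be a local field of characteristic $p$. Let $H<\SL_2(k)$ be a closed subgroup such that $H\cap U^+$ and $H\cap U^-$ are both nondiscrete and unbounded. Then there are a subfield $l$ and $c\in k^\times$ with $H\cap U^+=u^+(cl)$ and $H\cap U^-=u^-(c^{-1}l)$.
\end{lem}

\begin{proof}
The trace of $u^+(r)u^-(s)$ is $2+rs$. Hence some $\GL_2(k)$-conjugate $H'$ of $H$ contains $b=\operatorname{diag}(\lambda,\lambda^{-1})$ with $|\lambda|>1$. Put
\[
J^\pm=\{r:u^\pm(r)\in H'\},\qquad l=\{t\in k:tJ^+\subset J^+,\ tJ^-\subset J^-\}.
\]
The group $H'$ has arbitrarily small nontrivial unipotent elements with two different fixed points in $\mathbb P^1(k)$. So no neighborhood of $1$ in $H'$ is triangular, and Lemma~\ref{lem:tidy} gives $J^\pm\ne0$. If $\operatorname{diag}(z,z^{-1})\in H'$, then $z^{\pm2}\in l$. Thus the closed ring $l$ contains $\mathbb F_p((\lambda^{-2}))$, over which $k$ is finite, and so $l$ is a subfield.

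For small $r\in J^+$ and $s\in J^-$ write
\[
u^+(r)u^-(s)=u^-(s/z)\operatorname{diag}(z,z^{-1})\,u^+(r/z),\qquad z=1+rs .
\]
By Lemma~\ref{lem:tidy} all three factors lie in $H'$, so $z^2\in l$, $r/z\in J^+$ and $s/z\in J^-$. We claim that $J^+J^-\subset l$.

If $p$ is odd, then $4rs=(1+rs)^2-(1-rs)^2\in l$. Scaling by powers of $\lambda^2$ removes the assumption that $r$ and $s$ are small.

If $p=2$, we obtain $(rs)^2\in l$, as well as $r^2s=z^2(r/z)-r\in J^+$ and likewise $rs^2\in J^-$. By scaling, these relations hold for all $r\in J^+$ and $s\in J^-$. Fix $r,s\ne0$. The inclusions $r^2J^-\subset J^+$ and $s^2J^+\subset J^-$ show that $J^+$ and $J^-$ have the same dimension over $l$. It is at most $2$, since $sJ^+$ and $rJ^-$ lie in the quadratic extension $l^{1/2}$. If it were $2$, then $sJ^+=rJ^-=l^{1/2}$, so $l^{1/2}$ would preserve $J^\pm$, contrary to the definition of $l$. So it is $1$, and $r^2s\in lr$. This proves the claim.

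After a diagonal conjugation we may thus assume $J^+=J^-=l$, so that $\SL_2(l)\subset H'$. The group $H'\cap Z(b)$ normalizes $\SL_2(l)$. By Lemma~\ref{lem:tidy}, $\SL_2(l)(H'\cap Z(b))$ is an open subgroup of $H'$, and its commutators lie in $\SL_2(l)$. Let $h\in H'$. Small elements of $u^\pm(l)$ are commutators of small elements of $\SL_2(l)$, so $h$ conjugates them into $\SL_2(l)$. They generate the $l$-algebra $\Mat_2(l)$, so $h$ normalizes this algebra. The Skolem--Noether theorem now gives
\begin{equation}\label{eq:sandwich}
\SL_2(l)\subset H'\subset k^\times\GL_2(l).
\end{equation}

Our conjugation takes each of $U^\pm$ to a group $1+kN$, with $N$ nilpotent, which meets $H'$ in an unbounded set. By \eqref{eq:sandwich}, the class of $N$ in $\mathbb P(\Mat_2(k))$ is a limit of points of the compact set $\mathbb P(\Mat_2(l))$. So the fixed point of $1+kN$ lies in $\mathbb P^1(l)$. A further conjugation by $\GL_2(l)$ preserves \eqref{eq:sandwich} and returns the two groups to $U^+$ and $U^-$. The total conjugation is then diagonal, and the lemma follows from \eqref{eq:sandwich}.
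\end{proof}

\subsection{Measures invariant under $\SL_2$}

We need the following special case of the theorem of Mohammadi and Salehi Golsefidy.

\begin{thmA}[{\cite[Thm.~1.2]{MS}}]
Let $l_0$ be a local field, $\bG'$ a linear algebraic $l_0$-group, and $\Gamma'<\bG'(l_0)$ a discrete subgroup. Let $\iota:\SL_2\to\bG'$ be an $l_0$-homomorphism with finite central kernel. Then every $\iota(\SL_2(l_0))$-invariant ergodic probability measure on $\bG'(l_0)/\Gamma'$ is homogeneous.
\end{thmA}

\subsection{Subgroups that carry a measure}

The next two lemmas adapt arguments familiar from \cite{MT,EL-tori} and \cite[\S6]{ELM}. In the first, $\bG$ and $\Gamma$ are as in Theorem~\ref{thm:main}.

\begin{lem}\label{lem:carrier}
If $\bL$ carries an $A$-invariant probability measure, then $\bL$ is reductive and has no nontrivial $K$-characters.
\end{lem}

\begin{proof}
Let $\chi$ be a $K$-character of $\bL$, and put $|\chi|=\prod_{v\in S}|\chi|_v$. By the product formula, $|\chi|$ is trivial on $L\cap\Gamma$. So $gh\Gamma\mapsto|\chi|(h)$ is a well defined function on $gL\Gamma/\Gamma$. By (PR), $|\chi|$ is trivial on $g^{-1}Ag$. Hence $\chi$ is trivial on a maximal torus, and therefore on $\bL$.

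The geometric unipotent radical $\mathbf R$ of $\bL$ is defined over a finite purely inseparable extension of $K$. So some $p$-power of the character $\det(\Ad|_{\operatorname{Lie}\mathbf R})$ is defined over $K$, and hence is trivial. But $\mathbf R$ and a maximal torus of $\bL$, which is also maximal in $\bG$, lie in a common Borel subgroup of $\bG$. On this torus the character is a sum of $\dim\mathbf R$ positive roots. Therefore $\mathbf R$ is trivial.
\end{proof}

\begin{lem}\label{lem:normal}
Let $\bM$ be a nontrivial connected $K$-subgroup of $\bG$, and let $N<G$ be the group of elements all of whose components normalize $\bM$. If the set $\{g\Gamma:g^{-1}Ag\subset N\}$ has positive $\mu$-measure, then $\bM=\bG$.
\end{lem}

\begin{proof}
The normalizer scheme of $\bM$ has a smooth closed $K$-subgroup with the same points over every separable extension of $K$, and in particular over each $K_v$ \cite[Lemma~C.4.1]{CGP}. Let $\bL$ be its identity component. Since tori are connected, $g^{-1}Ag\subset N$ is equivalent to $g^{-1}Ag\subset L$.

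Maximal $K_v$-split tori of $\bL$ are conjugate under $\bL(K_v)$ \cite[Thm.~C.2.3]{CGP}. So the set of such $g$ is a double coset $N_G(A)g_0L$. As $N_G(A)/A$ is finite, this is a finite union of cosets $g_iL$, each invariant under $A$. By ergodicity one of the sets $g_iL\Gamma/\Gamma$ is conull. Thus $\bL$ carries $\mu$, so $\bL=\bG$ and $\bM$ is normal.
\end{proof}

\subsection{Leafwise measures and the Pinsker $\sigma$-algebra}

We collect the standard facts that we use. They can be found in \cite{EK2}, \cite[\S\S6--9]{EL-Pisa}, \cite[\S2]{EL-sym} and \cite[\S\S3.4--3.5]{ELM}. Products of local fields of any characteristic are allowed in \cite{EL-sym}. The cited sections of \cite{ELM} concern one local field but arbitrary discrete subgroups, and this covers our case: embed all the $K_v$ in one local field, and average $\mu$ over the resulting larger torus, in which $A$ is cocompact.

Let $U$ be a root group or a group $W^\pm(b)$. It acts freely at almost every point. We write $\mu_x^U$ for the leafwise measure, a Radon measure on $U$ defined up to a scalar, and put
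\[
\cI_x^U=\{u\in U:u\mu_x^U=\mu_x^U\}.
\]
Since $U$ is a torsion group, $u\mu_x^U\propto\mu_x^U$ already implies $u\in\cI_x^U$. For $U=U_\alpha$ we write $\mu_x^\alpha$ and $\cI_x^\alpha$.

\begin{enumerate}
\item[(L1)] There is a conull set $X'$ such that $1\in\supp\mu_x^U$ and $\mu_x^U\propto(\mu_{ux}^U)u$ whenever $u\in U$ and $x,ux\in X'$. For $a\in A$ we have $\mu_{ax}^U\propto a\mu_x^Ua^{-1}$ almost everywhere. The measure $\mu_x^\alpha$ is either almost surely a point mass or almost surely nonatomic. Let $\Psi$ be the set of roots for which it is nonatomic.
\item[(L2)] Conditional measures for a $\sigma$-algebra of $U$-invariant sets have, almost surely, the same leafwise measures along $U$ as the original measure. A probability measure is invariant under $u\in U$ if and only if almost all of its leafwise measures are invariant under left translation by $u$. Neither statement needs $A$-invariance.
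\item[(L3)] For $W=W^\pm(b)$, the measure $\mu_x^W$ is the product of the $\mu_x^\alpha$ with $U_\alpha\subset W$, and $\cI_x^W$ is the product of the corresponding groups $\cI_x^\alpha$. If $\alpha\ne\pm\beta$, $u_\alpha(r)\in\supp\mu_x^\alpha$ and $u_\beta(s)\in\supp\mu_x^\beta$, then each factor on the right of \eqref{eq:comm} lies in the corresponding group $\cI_x^{i\alpha+j\beta}$. Both assertions hold for almost every $x$.
\item[(L4)] There are numbers $s_\alpha>0$ such that $h_\mu(a)=\sum_{\alpha\in\Psi}s_\alpha\log^+|\alpha(a)|$ for all $a\in A$.
\item[(L5)] For any $b$-invariant probability measure, the Pinsker $\sigma$-algebra $\cP_b$ agrees modulo null sets with the $\sigma$-algebra of $W^+(b)$-invariant sets, and also with that of $W^-(b)$-invariant sets. It contains the $b$-invariant sets. For our $\mu$, the map $x\mapsto\cI_x^\alpha$ is $\cP_b$-measurable whenever $|\alpha(b)|\ne1$.
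\end{enumerate}

By (L4), $\Psi$ is nonempty. By ergodicity, $\cI_x^\alpha$ is either almost surely trivial or almost surely nontrivial. Let $\Psi_{\rm inv}\subset\Psi$ be the set of roots of the second kind. For such a root, apply (PR) to the infimum and the supremum of $|r|$ over the nontrivial elements $u_\alpha(r)\in\cI_x^\alpha$. This shows that $\cI_x^\alpha$ is almost surely nondiscrete and unbounded.

\section{High entropy part of Theorem~\ref{thm:simple}}\label{sec:high}

\begin{prop}\label{prop:high}
We have $\sigma_\beta\Psi=\Psi$ for every $\beta\in\Psi$, so $\Psi$ is a root system in its span. Every irreducible component of $\Psi$ of rank at least two is contained in $\Psi_{\rm inv}$.
\end{prop}

\begin{proof}
Since $h_\mu(a)=h_\mu(a^{-1})$ for all $a\in A$, (L4) yields a relation
\begin{equation}\label{eq:balance}
\sum_{\alpha\in\Psi}\lambda_\alpha\alpha=0\qquad\text{with all }\lambda_\alpha>0 .
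\end{equation}
We claim that
\begin{equation}\label{eq:reflect}
\alpha,\beta\in\Psi,\quad\alpha\ne-\beta,\quad(\alpha,\beta)<0\quad\Longrightarrow\quad\sigma_\beta\alpha\in\Psi_{\rm inv}.
\end{equation}
If $\alpha-\beta\notin\Phi$, then $C_{1j}=\pm1$ in \eqref{eq:comm}. By (L3), every root $\alpha+j\beta$ with $j\ge1$ then lies in $\Psi_{\rm inv}$, and $\sigma_\beta\alpha$ is one of them.

If $\alpha-\beta\in\Phi$, the $\beta$-string through $\alpha$ has four elements. So $\alpha$ and $\beta$ are short roots of a system of type $G_2$ at an angle of $120^\circ$, and $\sigma_\beta\alpha=\alpha+\beta$. Here $C_{11}=\pm2$, which settles the case $p\ne2$.

Let $p=2$. Label the roots of $G_2$ by their arguments, with $\alpha=-60^\circ$, $\beta=60^\circ$ and $\alpha+\beta=0^\circ$. Since $C_{12}$ and $C_{21}$ equal $\pm3$, the long roots $\pm30^\circ$ lie in $\Psi$. By \eqref{eq:balance}, some root of $\Psi$ has negative inner product with $\alpha+\beta$. By symmetry we may assume that it is $120^\circ$, $150^\circ$ or $180^\circ$. The first case of the claim gives the following rule: if a long and a short root of $\Psi$ make an angle of $150^\circ$, then the two short roots between them lie in $\Psi_{\rm inv}$. Applied to the pairs $(150^\circ,-60^\circ)$, $(30^\circ,180^\circ)$ and $(-30^\circ,120^\circ)$, the rule gives
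\[
150^\circ\in\Psi\ \Longrightarrow\ 180^\circ\in\Psi\ \Longrightarrow\ 120^\circ\in\Psi\ \Longrightarrow\ 0^\circ\in\Psi_{\rm inv}.
\]
This proves \eqref{eq:reflect}.

Put $\rho=\sum_{\alpha\in\Psi}\alpha$ and let $\beta\in\Psi$. By \eqref{eq:reflect}, $\sigma_\beta$ maps $\{\alpha\in\Psi:(\alpha,\beta)<0\}$ injectively into $\{\alpha\in\Psi:(\alpha,\beta)>0\}$, and it changes the sign of $(\alpha,\beta)$. Hence $(\rho,\beta)\ge0$, with equality only if this map is onto. Pairing \eqref{eq:balance} with $\rho$ forces equality for every $\beta\in\Psi$. Thus $\sigma_\beta\Psi=\Psi$.

Finally, if $\alpha$ lies in a component of rank at least two, there is $\beta\in\Psi\setminus\{\pm\alpha\}$ with $(\alpha,\beta)>0$. Applying \eqref{eq:reflect} to $\sigma_\beta\alpha$ and $\beta$ gives $\alpha\in\Psi_{\rm inv}$.
\end{proof}

\section{Low entropy part of Theorem~\ref{thm:simple}}\label{sec:low}

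The goal of this section is the following statement.

\begin{prop}\label{prop:low}
We have $\Psi_{\rm inv}=\Psi$.
\end{prop}

Assume throughout the section that $\alpha\in\Psi\setminus\Psi_{\rm inv}$, say $\alpha\in\Phi_v$. By Proposition~\ref{prop:high}, $-\alpha\in\Psi$ and $\alpha$ is orthogonal to $\Psi\setminus\{\pm\alpha\}$. Let $k=K_v$, with ring of integers $\fo$ and uniformizer $\theta^{-1}$. Put $q=|\theta|$, $u=u_\alpha$, $a=\check\alpha(\theta)$ and $W=W^+(a)$. Normalize the leafwise measures by $\mu_x^\alpha(u(\fo))=1$.

By (L3), $\mu_x^W$ is just $\mu_x^\alpha$. So after shrinking $X'$ we have
\begin{equation}\label{eq:inj}
x,wx\in X',\quad w\in W,\quad\mu_x^\alpha=\mu_{wx}^\alpha\quad\Longrightarrow\quad w=1 .
\end{equation}
Indeed, (L1) shows first that $w\in\supp\mu_x^W\subset U_\alpha$, and then that $w\in\cI_x^\alpha$. We also arrange that $X'$ is $a$-invariant and that the equivariance in (L1) holds on $X'$ for all powers of $a$.

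\subsection{Polynomial divergence}

Embed $\bG$ in $\GL_n$ over $k$ so that $\check\alpha$ is diagonal. Let $\SL_2$ act on $V=\Mat_n(k)$ by conjugation through $\varphi_\alpha$, and denote this action by a dot. Give $V$ the maximum norm. Let $V=\bigoplus V_m$ be the weight decomposition, let $Y^+$ be the projection of $Y$ to $\bigoplus_{m>0}V_m$, and let $V^{\rm fix}\subset V_0$ be the space of $\SL_2$-fixed vectors. Write $u(r)\cdot Y=\sum_{j\ge0}r^jD_jY$, where $D_jV_m\subset V_{m+2j}$, and put
\[
c_{m,j}(Y)=\|D_jY_{m-2j}\|\qquad(m>0,\ j\ge0).
\]
These numbers measure the coefficients of the polynomial $(u(r)\cdot Y)^+$. Part (1) of the next lemma is a characteristic free form of a well known observation, cf.\ \cite{Sh}.

\begin{lem}\label{lem:rep}\leavevmode
\begin{enumerate}
\item If all $c_{m,j}(Y)$ vanish, then $Y\in V^{\rm fix}$.
\item If all $c_{m,j}(Y)$ with $j\ge1$ vanish, then $Y$ is fixed by $U_\alpha$.
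\end{enumerate}
\end{lem}

\begin{proof}
In (1), the $U_\alpha$-orbit of $Y$ lies in $\bigoplus_{m\le0}V_m$, which is stable under the lower triangular group. The big cell is Zariski dense, so the submodule generated by $Y$ has no positive weights. By Weyl symmetry its only weight is $0$, and so it is a trivial module.

In (2), $(u(r)\cdot Y)^+$ does not depend on $r$. By (1), $u(s)\cdot Y-Y\in V^{\rm fix}$ for all $s$. The image of $Y$ in $V/V^{\rm fix}$ is thus $U_\alpha$-fixed, and so it involves only nonnegative weights. The same is then true of $Y$. Hence $u(s)\cdot Y-Y$ involves only positive weights. As it lies in $V_0$, it vanishes.
\end{proof}

The following alignment statement is a variant of \cite[Thm.~1.4]{EL-low}. We prove it by the method of \cite{Li,EKL,EL-low}, which goes back to Ratner \cite{Rat}.

\begin{lem}\label{lem:align}
There are a set $X_1$ of positive measure and a neighborhood $O$ of $1$ in $G$ with the following property. If $z\in O$, if $x$ and $zx$ lie in $X_1$, and if $\mu_x^\alpha=\mu_{zx}^\alpha$, then $z$ commutes with $U_\alpha$.
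\end{lem}

\begin{proof}
Let $M$ be twice the largest weight of $V$, and put $\delta=1/(50M^2)$.

\emph{Step 1: good sets.} Let $\varepsilon>0$ be small. Choose a compact set $\Omega\subset X'$ of measure at least $1-\varepsilon$ on which $x\mapsto\mu_x^\alpha$ is continuous. For $\kappa>0$, let $X_2$ be the set of $x\in X'$ with the following two properties.
\begin{enumerate}
\item[(a)] For every $i\ge0$, the set of $w\in u(\theta^i\fo)$ with $wx\notin\Omega$ has at most one quarter of the $\mu_x^\alpha$-measure of $u(\theta^i\fo)$.
\item[(b)] For every polynomial $Q:k\to V$ of degree at most $M$ with a coefficient of norm at least $q^{-M}$, the set of $u(r)$ with $r\in\fo$ and $\|Q(r)\|<\kappa$ has $\mu_x^\alpha$-measure at most $1/4$.
\end{enumerate}
The proportions in (a) are the conditional expectations of $1_{X\setminus\Omega}$ for the decreasing $\sigma$-algebras of $u(\theta^i\fo)$-invariant sets. By Doob's inequality, (a) fails on a set of measure at most $4\varepsilon$. Factoring a coordinate of $Q$ shows that the set in (b) lies in $M$ discs whose radii tend to $0$ with $\kappa$, uniformly in $Q$. As $\mu_x^\alpha$ is nonatomic, we can fix $\kappa$ so that $\mu(X_2)\ge1-5\varepsilon$.

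Let $X_1$ be the set of $x\in X'$ such that, for every $R\ge0$, the proportion of integers $|i|\le R$ with $a^ix\notin X_2$ is at most $\delta$. By the maximal ergodic theorem, $\mu(X_1)>0$ if $\varepsilon$ is small enough.

Suppose that the lemma fails for this $X_1$. Then there is a sequence of pairs $x,y=zx$ in $X_1$ with $\mu_x^\alpha=\mu_y^\alpha$, such that $z\to1$ and no $z$ commutes with $U_\alpha$. We omit the index of the sequence. Put $Y=z_v-1\in V$ and $c_{m,j}=c_{m,j}(Y)$.

\emph{Step 2: choice of two times.} For real $\tau$ define
\[
\ell(\tau)=\min_{c_{m,j}\ne0}\frac{2j\tau-\log_qc_{m,j}}m .
\]
This function is concave and piecewise linear, with slopes in $\{0\}\cup[1/M,M]$. By Lemma~\ref{lem:rep}(2), its slope near $-\infty$ is positive. Let $\tau_0\le0$ be maximal such that $\ell$ is strictly increasing on $(-\infty,\tau_0]$. Then $\ell(\tau_0)=\ell(0)$, and $\ell(0)\to\infty$ because $Y\to0$. Put $R=\ell(0)-\tau_0$, so that $R\to\infty$.

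Consider the integers $\tau\in[\tau_0-R/(2M),\tau_0]$, and put $t=\lfloor\ell(\tau)\rfloor$. For large $R$ there are at least $R/(3M)$ such integers. They satisfy
\[
|\tau|\le2R,\qquad|t|\le2R,\qquad t-\tau\ge R/2-1 ,
\]
and the map $\tau\mapsto t$ is at most $M$-to-one. So the number of these $\tau$ for which one of $a^\tau x$, $a^tx$, $a^ty$ lies outside $X_2$ is at most $(1+2M)\delta(4R+1)<R/(3M)$. Fix $\tau$ such that all three points lie in $X_2$.

\emph{Step 3: passage to the limit.} Put
\[
w_r=u(\theta^{2(t-\tau)}r),\qquad P(r)=w_ra^t\cdot Y=a^{t-\tau}u(r)a^\tau\cdot Y .
\]
For $m>0$, the coefficient of $r^j$ in the $V_m$-component of $P$ has norm $q^{mt-2j\tau}c_{m,j}$. By the choice of $t$, the largest of these norms lies in $[q^{-M},1]$.

The map $u(r)\mapsto w_r$ takes $\mu^\alpha_{a^\tau x}$ to a multiple of $\mu^\alpha_{a^tx}=\mu^\alpha_{a^ty}$. Apply (b) at $a^\tau x$, and (a) at $a^tx$ and $a^ty$. We find $r\in\fo$ with
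\[
x'=w_ra^tx\in\Omega,\qquad y'=w_ra^ty\in\Omega,\qquad\kappa\le\|P(r)^+\|\le1 .
\]
By (L1), $\mu_{x'}^\alpha=\mu_{y'}^\alpha$. Moreover $y'=z'x'$, where $z'_v=1+P(r)$ and $z'$ agrees with $z$ at the other places.

We check that $P(r)-P(r)^+\to0$. Fix an $a$-stable complement $V'$ of $V^{\rm fix}$ and write $Y=Y^{\rm fix}+Y'$ accordingly. The contribution of $Y^{\rm fix}$ tends to $0$. By Lemma~\ref{lem:rep}(1), $\max c_{m,j}(\cdot)$ is a norm on $V'$. Since
\[
c_{m,j}(a^\tau\cdot Y')=q^{(m-2j)\tau}c_{m,j}\le q^{-m(t-\tau)}\to0 ,
\]
we have $a^\tau\cdot Y'\to0$. The group $u(\fo)$ is compact and $a^{t-\tau}$ does not expand the nonpositive weight spaces, so the assertion follows.

Along a subsequence, $z'$ therefore converges to $w=1+N$, where $N\ne0$ involves only positive weights. This matrix is invertible, so it lies in $G_v$, and hence in $W$. Along a further subsequence $x'\to x_\infty\in\Omega$. Then $wx_\infty\in\Omega$, and $\mu^\alpha_{x_\infty}=\mu^\alpha_{wx_\infty}$ by continuity. This contradicts \eqref{eq:inj}.
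\end{proof}

\subsection{Exceptional returns}

As in \cite[\S5]{EKL} and \cite[\S6]{ELM}, alignment produces special elements of $\Gamma$. In general such elements can exist, so we use their centralizers to reach a contradiction.

\begin{proof}[Proof of Proposition~\ref{prop:low}]
Choose $b\in A$ with $\alpha(b)=1$ and $|\beta(b)|\ne1$ for all $\beta\ne\pm\alpha$. Then $\mu^\alpha_{bx}=\mu_x^\alpha$ almost everywhere. By recurrence, for almost every $x=g\Gamma\in X_1$ there are $i\ge1$ and $z\in O\cap G[1]$ with $b^ix=zx\in X_1$. Thus $z^{-1}b^i=g\gamma g^{-1}$ for some $\gamma\in\Gamma$. By Lemma~\ref{lem:align}, $g\gamma g^{-1}$ commutes with $U_\alpha$.

At each place, use a Chevalley basis. Then $\Ad(b^i)$ is diagonal and all principal minors of $\Ad(z^{-1})$ are units. So the characteristic polynomials of $\Ad(z^{-1}b^i)$ and $\Ad(b^i)$ have the same Newton polygon. It follows that the eigenvalue $1$ of $\Ad(\gamma)$ has multiplicity at most $\rank\bG+2$.

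Replace $\gamma$ by a power $\gamma^{p^e}$ which is semisimple. This does not change the multiplicity. The connected centralizer of $\gamma$ is then a reductive $K$-subgroup of maximal rank whose dimension is this multiplicity \cite[9.1, 13.19]{Bo}. It contains $g_v^{-1}\bU_\alpha g_v$. Its derived group is therefore a three dimensional connected $K$-group $\bM$ with $\bU_\alpha\subset g_v\bM g_v^{-1}$.

There are only countably many $K$-subgroups. So for one fixed such $\bM$, the set
\[
D=\{g\in G:\bU_\alpha\subset g_v\bM g_v^{-1}\}
\]
has positive measure for the lift of $\mu$ to $G$. Since $-\alpha\in\Psi$, the conditional measures on small pieces of $U_{-\alpha}$-orbits are nonatomic. Hence for almost every $g\in D$ there is $w\in U_{-\alpha}\setminus\{1\}$ with $wg\in D$. Then $g_v\bM g_v^{-1}$ contains both $\bU_\alpha$ and $w^{-1}\bU_\alpha w$. These generate $\varphi_\alpha(\SL_2)$, so by dimension $g_v\bM g_v^{-1}=\varphi_\alpha(\SL_2)$. In particular $g_v^{-1}\mathbf A_vg_v$ normalizes $\bM$.

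If $S$ had a second place, the Newton polygon there would bound the multiplicity by $\rank\bG$. The connected centralizer would be a torus, which it is not. So $S=\{v\}$, and Lemma~\ref{lem:normal} gives $\bM=\bG$. Then $|S|\rank\bG=1$, contrary to our assumption.
\end{proof}

\section{Proof of Theorem~\ref{thm:simple}}\label{sec:simple}

\subsection{The invariance groups are lines over subfields}

\begin{prop}\label{prop:lines}
There are a closed cocompact subgroup $A_0<A$, which is a product of subgroups of the $\mathbf A_v(K_v)$, and an $A_0$-invariant probability measure $\mu_0$ with
\begin{equation}\label{eq:mu0}
\mu=\int_{A/A_0}a_*\mu_0\,da ,
\end{equation}
such that the following holds. The leafwise measures of $\mu_0$ are the $\mu_x^U$, and they satisfy \textup{(L3)} at $\mu_0$-almost every point. They are trivial for roots outside $\Psi$. For $\alpha\in\Psi$ and $\mu_0$-almost every $x$,
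\[
\cI_x^\alpha=\cI^\alpha:=u_\alpha(c_\alpha l_\alpha),
\]
where the subfields $l_\alpha=l_{-\alpha}$ and the scalars $c_\alpha=c_{-\alpha}^{-1}$ do not depend on $x$.
\end{prop}

\begin{proof}
Fix a regular $b\in A$, and let $\mathcal H_x<G$ be the stabilizer of the conditional measure $\mu_x^{\cP_b}$. By (L5) and (L2), almost surely $\mathcal H_x\cap U_\alpha=\cI_x^\alpha$ for every root $\alpha$. For $\alpha\in\Psi$, Propositions~\ref{prop:high} and~\ref{prop:low} allow us to apply Lemma~\ref{lem:sl2} to $\varphi_\alpha^{-1}(\mathcal H_x)$. We obtain
\[
\cI_x^{\pm\alpha}=u_{\pm\alpha}\bigl(c_\alpha(x)^{\pm1}l_\alpha(x)\bigr).
\]
The field $l_\alpha(x)$ is the set of ratios of elements of the line $c_\alpha(x)l_\alpha(x)$. By (L1) it is an $A$-invariant measurable function of $x$, and so it equals a fixed field $l_\alpha$ almost everywhere.

Put $A_0=\{a\in A:\beta(a)\in l_\beta\text{ for all }\beta\in\Psi\}$. For $\alpha\in\Psi$, the group $\check\alpha(l_\alpha^\times)$ lies in the group generated by $\cI_x^{\pm\alpha}$, and hence in $\mathcal H_x$. It therefore normalizes each $\mathcal H_x\cap U_\beta$, which means that it lies in $A_0$. Also $A_0$ contains $\bigcap_{\beta\in\Psi}\ker\beta$. These subgroups together generate a cocompact subgroup of $A$.

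The map $x\mapsto(c_\alpha(x)l_\alpha^\times)_{\alpha\in\Psi}$ takes values in the compact group $\prod k_\alpha^\times/l_\alpha^\times$. It is equivariant for an action of $A$ by translations with kernel $A_0$. By ergodicity, its values lie almost surely in one orbit, a copy of $A/A_0$. Let $\mu_0$ be the conditional measure on a typical fiber. It is $A_0$-invariant and satisfies \eqref{eq:mu0}. By (L5), the map is $\cP_b$-measurable for every regular $b$. So (L2) and (L5) give the assertions on leafwise measures.
\end{proof}

By (L2), $\mu_0$ is invariant under every $\cI^\alpha$. By \eqref{eq:mu0}, an $A$-invariant set has the same measure for $\mu_0$ as for $\mu$.

\subsection{Applying the measure classification for $\SL_2$}

Let $\Psi'$ be a nonempty union of irreducible components of $\Psi$, at most one from each $\Phi_v$. Let $E'=\prod_vE'_v$ be the closed group generated by the $\cI^\beta$ with $\beta\in\Psi'$. It is normalized by $A_0$. So the $E'$-ergodic components $\nu_x$ of $\mu_0$ satisfy $\nu_{ax}=a_*\nu_x$ almost everywhere, for each $a\in A_0$.

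The group $E'$ contains $\check\beta(l_\beta^\times)$ for all $\beta\in\Psi'$. We can therefore choose $b\in E'\cap A$ such that $\beta(b)=1$ for the roots orthogonal to $\Psi'$, and $|\beta(b)|\ne1$ for all other roots. Put
\[
\Sigma_x=E'\cdot\bigl(\Stab(\nu_x)\cap Z(b)\bigr).
\]

\begin{prop}\label{prop:comp}
For $\mu_0$-almost every $x=g\Gamma$ the following hold.
\begin{enumerate}
\item The set $\Sigma_x$ is a closed subgroup in which $E'$ is normal, and $\nu_x$ is the $\Sigma_x$-invariant probability measure on the closed orbit $\Sigma_xx$.
\item For every compact open subgroup $O<\Sigma_x$, the group $\Gamma\cap g^{-1}E'Og$ is Zariski dense in $\bG$.
\end{enumerate}
Moreover, each component of $\Psi'$ is one of the systems $\Phi_v$.
\end{prop}

\begin{proof}
(1) Pick a root $\alpha_v\in\Psi'\cap\Phi_v$ whenever this set is nonempty. Embed $l_0=\mathbb F_p((t))$ continuously in every $K_v$, with image in $l_{\alpha_v}$ whenever $\alpha_v$ is defined. Then $G$ is the group of $l_0$-points of $\bG'=\prod_v\cR_{K_v/l_0}(\bG_{K_v})$. The maps $\varphi_{\alpha_v}$, twisted by the scalars $c_{\alpha_v}$, define a diagonal $l_0$-embedding $\iota:\SL_2\to\bG'$ with $\iota(\SL_2(l_0))\subset E'$.

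Suppose $f\in L^2(\mu_0)$ is fixed by $\iota(\SL_2(l_0))$. By Mautner's lemma, $f$ is fixed by each $\cI^{\pm\alpha_v}$. In general, if $\alpha\in\Psi'$ and $f$ is fixed by $\cI^{\pm\alpha}$, then it is fixed by $\check\alpha(l_\alpha^\times)$. By Mautner's lemma again, it is then fixed by $\cI^{\pm\beta}$ for all $\beta\in\Psi'$ with $(\alpha,\beta)\ne0$. As the components are irreducible, $f$ is fixed by $E'$. So the $\nu_x$ are also the ergodic components for $\iota(\SL_2(l_0))$, and they are homogeneous by Theorem~A. Almost surely $x\in\supp\nu_x$.

Sets invariant under $E'$ are invariant under $b$. By (L5) and (L2), $\nu_x$ has the same leafwise measures along $W^\pm(b)$ as $\mu_0$. The roots of $\Psi\setminus\Psi'$ are trivial on $b$. Hence (L2) and (L3) give
\begin{equation}\label{eq:horo}
\Stab(\nu_x)\cap W^\pm(b)=\cI^\pm:=\prod_{\beta\in\Psi',\ U_\beta\subset W^\pm(b)}\cI^\beta .
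\end{equation}
So $\Stab(\nu_x)\cap Z(b)$ normalizes $\cI^+$ and $\cI^-$, and therefore $E'$. Thus $\Sigma_x$ is a group, and by Lemma~\ref{lem:tidy} it is open in $\Stab(\nu_x)$. The orbits in $\supp\nu_x$ of any open subgroup of $\Stab(\nu_x)$ containing $E'$ are open and $E'$-invariant. By ergodicity there is only one such orbit. This proves (1).

(2) The last remark also shows that $\Gamma\cap g^{-1}E'Og$ is a lattice in the noncompact group $g^{-1}E'Og$, so it is infinite. Let $\bM_g$ be the identity component of its Zariski closure. This is a nontrivial connected $K$-group. It does not depend on $O$, since the groups $E'O$ are commensurable. It depends measurably on $g$, and
\[
\bM_{ag\gamma}=\gamma^{-1}\bM_g\gamma\qquad(a\in A_0,\ \gamma\in\Gamma).
\]
There are countably many $K$-subgroups. So it suffices to show that $\bM=\bG$ whenever the set $X_\bM=\{g\Gamma:\bM_g=\bM\}$ has positive $\mu_0$-measure.

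Let $N=\prod N_v$ be as in Lemma~\ref{lem:normal}. Sending $g\Gamma$ to $gN$, where $g$ is chosen with $\bM_g=\bM$, defines an $A_0$-equivariant map $X_\bM\to G/N$. By Chevalley's theorem, $G_v/N_v$ injects equivariantly into the projective space of a representation of $\bG$ over $K_v$. Two distinct weights of $\mathbf A_v$ have different absolute values at some element of $A_0$. Apply (PR) to the ratio of the norms of the two corresponding weight components. It follows that almost every image point has a single nonzero weight component, and so is fixed by $\mathbf A_v$. Hence $g^{-1}Ag\subset N$ for almost every point of $X_\bM$. The set $\{g\Gamma:g^{-1}Ag\subset N\}$ is $A$-invariant, so it has positive $\mu$-measure. Lemma~\ref{lem:normal} gives $\bM=\bG$.

For the last assertion, suppose $\Psi'$ meets $\Phi_v$. By (1) and (2), the infinite group $E'_v$ is normalized by a Zariski dense subgroup of $G_v$, so it is Zariski dense. Its open subgroups are Zariski dense as well, because their Zariski closures contain all $\bU_\beta$ with $\beta\in\Psi'\cap\Phi_v$. By Lemma~\ref{lem:tidy} and \eqref{eq:horo}, some open subgroup of $E'_v$ lies in $\cI^-Z(b)\cI^+$. Comparing dimensions, we find that every $\beta\in\Phi_v$ with $|\beta(b)|\ne1$ belongs to $\Psi'$. So each root of $\Phi_v$ either lies in $\Psi'$ or is orthogonal to $\Psi'$. As $\Phi_v$ is irreducible, $\Phi_v\subset\Psi'$.
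\end{proof}

Applying the proposition to each component of $\Psi$ separately, we find that $\Psi=\bigsqcup_{v\in S'}\Phi_v$ for a nonempty set $S'\subset S$. From now on we take $\Psi'=\Psi$, and we write $E=\prod_{v\in S'}E_v$ for $E'$.

\begin{lem}\label{lem:subfield}
For $v\in S'$, the group $E_v$ is a subfield subgroup.
\end{lem}

\begin{proof}
Since $E$ preserves $\mu_0$, (L2) gives $E\cap U_\gamma=\cI^\gamma$ for all $\gamma\in\Phi_v$. Conjugate the Chevalley system by an element of the adjoint torus so that $c_\alpha=1$ for the simple roots. For simple $\alpha$, the group $E_v$ then contains $u_\alpha(1)u_{-\alpha}(-1)u_\alpha(1)$, which conjugates $u_\gamma(r)$ to $u_{\sigma_\alpha\gamma}(\pm r)$. It follows that $\cI^\gamma=u_\gamma(l_\gamma)$ for every $\gamma$, and that $l_\gamma$ depends only on the length of $\gamma$. This finishes the simply laced case.

Otherwise let $l$ and $l'$ be the fields of the short and the long roots. Let $m\in\{2,3\}$ be the ratio of the squared lengths. Take adjacent simple roots $\alpha$ and $\beta$, with $\alpha$ long and $\beta$ short. Then $\alpha+\beta$ is short, $\alpha+m\beta$ is long, and $C_{11},C_{1m}\in\{\pm1\}$. By (L3), $l'\subset l$ and $s^m\in l'$ for all $s\in l$. If $p\ne m$, the $m$-th powers contain a neighborhood of $1$ in $l$, so $l'=l$. If $p=m$, then $l^p\subset l'\subset l$, so $l'$ is $l$ or $l^p$.
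\end{proof}

\subsection{Every place contributes}\label{sec:places}

\begin{prop}\label{prop:places}
We have $S'=S$.
\end{prop}

\begin{proof}
Suppose that $S''=S\setminus S'$ is nonempty. Put $F=\prod_{w\in S''}G_w$ and $F_1=F\cap G[1]$. By the definition of $A_0$ we have $A\cap F\subset A_0$. Choose $a\in A\cap F$ with $|\beta(a)|\ne1$ for all roots $\beta$ of $F$. Define
\[
C_x=\Stab(\nu_x)\cap F,\qquad O_x=C_x\cap F_1,\qquad B_n=\bigcap_{|i|\le n}a^iF_1a^{-i}.
\]
Then $C_{ax}=aC_xa^{-1}$. We show that, for $\mu_0$-almost every $x$, the index $[O_x:O_x\cap B_n]$ grows both subexponentially and exponentially in $n$.

\emph{Step 1: the growth is subexponential.} The leafwise measures of $\mu$ along $W^\pm(a)$ are trivial. By (L1), there is a conull set $X'$ such that $y,wy\in X'$ with $w\in W^\pm(a)$ forces $w=1$. The set $X''$ of points $y$ with $cy\in X'$ for Haar almost every $c\in A$ has the same property. It is $A$-invariant and $\mu$-conull, so $\nu_x(X'')=1$ for $\mu_0$-almost every $x$. For such $x$,
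\begin{equation}\label{eq:nohoro}
C_x\cap AW^\pm(a)\subset A .
\end{equation}

Consider the compact sets
\[
D_n^\pm=\Bigl(\bigcap_{i=0}^na^{\pm i}F_1a^{\mp i}\Bigr)\setminus a^{\mp1}F_1a^{\pm1}.
\]
They decrease with $n$, and $\bigcap_nD_n^\pm\subset AW^\pm(a)\setminus A$. Let $Y_n$ be the set of $x$ for which $C_x$ meets $D_n^+\cup D_n^-$. By \eqref{eq:nohoro} and compactness, the sets $Y_n$ decrease to a $\mu_0$-null set.

If $c\in(O_x\cap B_n)\setminus B_{n+1}$, then $a^{\pm n}ca^{\mp n}\in D_n^\pm$ for one of the signs. Hence $a^nx$ or $a^{-n}x$ lies in $Y_n$, and so in $Y_R$ for every $R\le n$. Apply the pointwise ergodic theorem to $Y_R$ and let $R\to\infty$. For almost every $x$, the set of $n$ with $O_x\cap B_n\ne O_x\cap B_{n+1}$ therefore has density zero. The indices $[B_n:B_{n+1}]$ are bounded, so
\begin{equation}\label{eq:subexp}
\log[O_x:O_x\cap B_n]=o(n).
\end{equation}

\emph{Step 2: $O_x$ has Zariski dense projections.} Fix $w\in S''$ and put $O=\Sigma_x\cap G[1]$. The group $E$ projects trivially to $G_w$. So by Proposition~\ref{prop:comp}(2), $O$ has Zariski dense projection to $G_w$. As $\bG$ is perfect, the same is true of $[O,O]$.

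Here $Z(b)=AF$, so $\Sigma_x$ is generated by its normal subgroup $E$ and a subgroup of $AF$. Hence $[\Sigma_x,\Sigma_x]\subset E\times F$. Since $E\subset\Sigma_x$, the projection of $[O,O]$ to $F$ is contained in $O_x$. Thus $O_x$ has Zariski dense projection to $G_w$.

\emph{Step 3: the growth is exponential.} Let $\fo$ be the ring of integers of $K_w$ and $\varpi$ a uniformizer. Let $\bar G$ be the adjoint Chevalley group over $K_w$, with torus $\bar A$, congruence subgroups $\bar G[n]$, and Lie algebras $\ft\subset\fg$. Let $Q<\bar G[1]$ be the image of $O_x$. It is compact and Zariski dense. Put
\[
Q_n=Q\cap(\bar A\cap\bar G[1])\bar G[n].
\]
The image of $O_x\cap B_n$ lies in $Q_n$, so $[O_x:O_x\cap B_n]\ge[Q:Q_n]$.

No nonzero submodule of $\fg$ is contained in $\ft$. Indeed, the action of the root groups shows that its elements are killed by the differentials of all roots, and these span $\ft^*$ because $\bar G$ is adjoint. Now let $Y\in\fg$ be nonzero. It is not fixed by $\bar G$, since otherwise it would span a submodule of $\ft$. So the vectors $\Ad(h)Y-Y$, for $h\in\bar G$, span a nonzero submodule, and they do not all lie in $\ft$. By Zariski density, $\Ad(h)Y-Y\notin\ft$ for some $h\in Q$. By compactness there is $N\geq1$ such that, for every $Y\in\fg(\fo)\setminus\varpi\fg(\fo)$, some $h\in Q$ satisfies
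\begin{equation}\label{eq:move}
\Ad(h)Y-Y\notin\ft+\varpi^N\fg(\fo).
\end{equation}

Say that $c$ has \emph{level} $n$ if $c\in\bar G[n]\setminus\bar G[n+1]$. Let $c\in Q$ have level $n\ge N$. Under the standard equivariant isomorphism
\[
\bar G[n]/\bar G[2n]\cong\varpi^n\fg(\fo)/\varpi^{2n}\fg(\fo),
\]
it corresponds to $\varpi^nY$ with $Y\notin\varpi\fg(\fo)$. Choose $h$ as in \eqref{eq:move}. The commutator $c'=hch^{-1}c^{-1}\in Q$ corresponds to $\varpi^n(\Ad(h)Y-Y)$. It lies in $\bar G[n+1]$ because $h\in\bar G[1]$, and it does not lie in $Q_{n+N}$ by \eqref{eq:move}. So $Q_n\ne Q_{n+N}$, and the level of $c'$ is strictly between $n$ and $n+N$.

The infinite compact group $Q$ contains an element of level at least $N$. Starting from it and iterating, we get $Q_n\ne Q_{n+2N}$ for all large $n$. Thus $[Q:Q_n]$ grows exponentially, which contradicts \eqref{eq:subexp}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
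By Proposition~\ref{prop:places} and Lemma~\ref{lem:subfield}, $E=\prod_{v\in S}E_v$ is a product of subfield subgroups. Now $b$ is regular, so $\Sigma_x=EC$ with $C=\Stab(\nu_x)\cap A$. The group $A\cap E$ contains $\check\alpha(l_\alpha^\times)$ for all $\alpha\in\Phi$, so it is cocompact in $A$. The measures
\[
\int_{A/A\cap E}a_*\nu_x\,da=\int_{A/A\cap\Sigma_x}a_*\nu_x\,da
\]
are $A$-invariant, and by \eqref{eq:mu0} their average with respect to $\mu_0$ is $\mu$. Since $\mu$ is ergodic, almost all of them equal $\mu$. By Proposition~\ref{prop:comp}(1), this is \eqref{eq:ah}.
\end{proof}

\section{Semisimple groups and forms of $\SL_d$}

\subsection{Proof of Theorem~\ref{thm:main}}

The group $\bG$ itself carries $\mu$. Choose a group $\bL$ of least dimension that carries $\mu$. Replacing $A$ by $g^{-1}Ag$ and $\mu$ by $g^{-1}_*\mu$, we may assume that $g=1$ in \eqref{eq:carry}. Put
\[
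\tilde L=T\times\prod_jH_j,\qquad\tilde A=T\times\prod_jA_j,\qquad\tilde\Gamma=\Gamma_0\times\prod_j\Gamma_j,\qquad L^+=\pi(\tilde L).
\]
By Lemma~\ref{lem:carrier} and reduction theory \cite[Ch.~I, \S3.2]{Ma}, $T/\Gamma_0$ is compact and $\tilde\Gamma$ is a lattice in $\tilde L$.

\emph{Step 1: lifting the measure.} As $\pi$ is a finite morphism, the map $\tilde L\to L$ is proper with finite kernel. The split group $L$ is generated by $A$ and its root groups, while $L^+$ is generated by $A'$ and the same root groups. So $L^+$ is closed and normal, $L=AL^+$, and $L/L^+$ is compact and abelian. The lattice $\pi(\tilde\Gamma)$ of $L^+$ has finite index in the discrete group $\Gamma\cap L^+$, and $L^+\Gamma$ is closed \cite[Thm.~1.13]{Rag}. Hence $L\Gamma/\Gamma$ maps onto the compact abelian group $L/L^+(L\cap\Gamma)$. On this group $A$ acts transitively and $A'$ acts trivially.

Let $\mu'$ be a typical $A'$-ergodic component of $\mu$. By ergodicity of $\mu$,
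\[
\mu=\int_{A/A'}a_*\mu'\,da .
\]
The measure $\mu'$ lives on a single fiber of the above map. After translating it by an element of $A$, we may assume that this fiber is $L^+\Gamma/\Gamma$. The map $\bar\pi:\tilde L/\tilde\Gamma\to L^+\Gamma/\Gamma$ is an equivariant finite covering. Lift $\mu'$ uniformly along its fibers and take a typical ergodic component. We obtain an $\tilde A$-invariant ergodic probability measure $\tilde\mu$ with $\bar\pi_*\tilde\mu=\mu'$.

\emph{Step 2: the lift is a product.} The marginal $\mu_j$ of $\tilde\mu$ on $H_j/\Gamma_j$ is $A_j$-ergodic. The group $A_j$ acts trivially on the remaining coordinates. So the conditional measures on $H_j/\Gamma_j$, given those coordinates, are $A_j$-invariant. They average to $\mu_j$, and hence they are almost all equal to $\mu_j$. The marginal on $T/\Gamma_0$ is $m_T$. Thus $\tilde\mu=m_T\times\mu_1\times\dots\times\mu_r$, which gives \eqref{eq:main}.

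\emph{Step 3: the factors.} Suppose that a proper connected $K_j$-subgroup $\bM\subset\bH_j$ carries $\mu_j$, with $h\in H_j$ in the role of $g$. Replace $\bH_j$ by $\bM$ in the source of $\pi$, and let $\bL'$ be the image. This is a connected $K$-group of smaller dimension than $\bL$, and $\pi(h)^{-1}A'\pi(h)\subset L'$. Since $A'$ is Zariski dense in each $\mathbf A_v$, also $\pi(h)^{-1}A\pi(h)\subset L'$. So the set $\pi(h)L'\Gamma/\Gamma$ is $A$-invariant. It is conull for $\mu'$, and hence for $\mu$. This contradicts the choice of $\bL$.

Consequently, if $|S_j|\rank\bH_j\ge2$ and $\mu_j$ has positive entropy, Theorem~\ref{thm:simple} gives (I). If $\mu_j$ does not have positive entropy, (Z) holds. Finally, $\cR_{K_j/K}(\bH_j)$ splits over each $K_v$ with $v\in S$, so these places split completely in $K_j$. Therefore $|S_j|\rank\bH_j=1$ is exactly case (R).

For the converse, the product of the ergodic measures is ergodic for the product group $\tilde A$, so its image under $\bar\pi$ is $A'$-ergodic. An $A$-invariant set therefore has the same measure, $0$ or $1$, for all $A$-translates of this image. \qed

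\subsection{Proof of Corollary~\ref{cor:SL}}

Let $\bL$ be given by Theorem~\ref{thm:main}. Over a separable closure $K_s$ we have $\bG\cong\SL_d$. As $\bL$ is connected, reductive and of maximal rank, it is conjugate there to the group of all block diagonal matrices of determinant one with $n$ blocks of given sizes. The projections $e_1,\dots,e_n$ onto the blocks are the primitive central idempotents of the algebra spanned by $\bL(K_s)$.

In case (1) they are permuted by $\operatorname{Gal}(K_s/K)$. The sum $e$ over an orbit is an idempotent of $B$. If $e\ne1$, then $h\mapsto\operatorname{Nrd}(eh+1-e)$ is a nontrivial $K$-character of $\bL$, which Lemma~\ref{lem:carrier} excludes; compare \cite[\S6]{ELM}. In case (2), $\bG\cong\SL_1(D)$ over $K'$. The sum over an orbit of $\operatorname{Gal}(K_s/K')$ is a nonzero idempotent of the division algebra $D$, so it equals $1$.

In both cases the Galois group is transitive on the blocks. So all blocks have size $d/n$, and $r\le1$. If $r=1$, then $H_1$ has total rank $n(d/n-1)|S|$. This equals one only if $d=2$ and $|S|=1$, so (R) does not occur.

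Entropy is positively homogeneous on $A$ and unchanged by the maximal compact subgroup of $A$. So $\mu$ has positive entropy for some element of the cocompact subgroup $A'$. Translations of $T/\Gamma_0$ have zero entropy. Hence \eqref{eq:main} shows that $r=1$ and that (Z) fails. Thus $\mu_1$ is almost homogeneous, say with data $(\nu_1,\Sigma_1)$. The measure $\nu=\bar\pi_*(m_T\times\nu_1)$ is homogeneous under the closed group $\Sigma=g\pi(T\times\Sigma_1)g^{-1}$, and $A\cap\Sigma$ is cocompact in $A$. Now \eqref{eq:main} becomes \eqref{eq:ah}. \qed

\end{document}
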